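\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propn}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:} }
\title{Isoparametric Hypersurfaces and Polar Foliations of the Cayley Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Isoparametric hypersurfaces and polar foliations of complex and quaternionic projective spaces are classified by lifting them to a sphere. No such lift exists for the Cayley projective plane. We settle this remaining case. Every isoparametric hypersurface, complete or not, is an open part of a geodesic sphere or of a tube around a totally geodesic quaternionic projective plane. There are exactly eight non-trivial polar foliations, and exactly one of them is inhomogeneous.
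\end{abstract}

\section{Introduction}

Let $M=\OO P^2$ be the Cayley projective plane, with its symmetric metric of curvature $\frac14\le K\le1$, and let $\Delta=-\tr\nabla^2$. A connected hypersurface is {\it isoparametric} if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. A singular Riemannian foliation (with connected leaves) of codimension $k$ is {\it polar} if every point lies on a {\it section}, that is, a complete connected totally geodesic $k$-dimensional submanifold which meets all leaves orthogonally. It is {\it non-trivial} if $0<k<\dim M$, and {\it homogeneous} if its leaves are the orbits of a group of isometries.

The classification of these objects in the compact rank one symmetric spaces goes back to Cartan. M\"unzner proved in \cite{Mun} that {\it an isoparametric hypersurface of a sphere is part of a level set of a polynomial of degree $1,2,3,4$ or $6$}. The last open case in spheres was settled by Chi \cite{Ch}, and higher codimension by Thorbergsson \cite{Th}. Dom\'{\i}nguez-V\'azquez \cite{D} and Dom\'{\i}nguez-V\'azquez and Gorodski \cite{DG} reduced the problem in $\C P^n$ and $\HH P^n$ to these results through the Hopf fibrations. This method does not apply to $M$.

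For $M$, Iwata \cite{I} showed that {\it the homogeneous hypersurfaces are the geodesic spheres and the tubes around $\HH P^2$}. The homogeneous polar foliations were listed by Podest\`a and Thorbergsson \cite{PT}, with an addition by Gorodski and Kollross \cite{GK}. Tang \cite{Ta} studied the multiplicities of closed examples by topological methods, and Murphy \cite{Mur} treated curvature-adapted hypersurfaces. We know of no classification without such extra hypotheses.

Fix $x\in M$, and let $H:S^{15}\to S^8$ be the Hopf map on the unit sphere of $T_xM$. For $j=1,2,3,4$, let $\F_j$ be the partition of $M$ into the sets
$$\{\exp_x(tu):H(u)\in\mathcal O\},\qquad 0\le t\le\pi,$$
where $\mathcal O$ is an orbit of $SO(j)\times SO(9-j)$ in $S^8$. We prove

\begin{theorem}
\begin{enumerate}
\item Every isoparametric hypersurface of $M$ is an open part of a geodesic sphere or of a tube around a totally geodesic $\HH P^2$.
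\item Up to isometry, $M$ has exactly eight non-trivial polar foliations:
\begin{enumerate}
\item the two foliations of codimension one given by part 1;
\item $\F_1,\F_2,\F_3,\F_4$, of codimension two;
\item the orbit foliations of $SO(3)\times G_2$ and $SU(3)\cdot SU(3)$, of codimension two.
\end{enumerate}
Only $\F_4$ is inhomogeneous.
\end{enumerate}
\end{theorem}

Part 1 rests on the next statement, which produces a global eigenfunction from a germ of a hypersurface.

\begin{theorem}
Every isoparametric hypersurface of $M$ lies in a level set of a function $f:M\to[-1,1]$ whose restriction to each geodesic is a trigonometric polynomial of degree at most $g$, and which satisfies
\begin{equation}\label{CM}
|\nabla f|^2=g^2(1-f^2),\qquad \Delta f=g(g+11)f+\tfrac{g^2}{2}(m_+-m_-).
\end{equation}
The critical sets $F_\pm=f^{-1}(\pm1)$ are connected submanifolds of codimension $m_\pm+1$, and $(g,m_+,m_-)$ is $(1,15,7)$ or $(2,7,4)$.
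\end{theorem}

Theorem 2 has a parallel in the work of Ranjan and Santhanam \cite{RS}. They study an eigenfunction equal to $A\cos t+B\sin t+C$ along every geodesic. Its critical manifolds lie at a fixed distance from each other, the exponential map fibres spheres of directions over them, and the trace of the Hessian on them ties the eigenvalue to the multiplicities. The case $g=1$ above is their function without saddle points. We use a similar trace computation in higher degree.

The reflection in focal points, the iterated Laplacian of $f^2$ and the use of two disc bundles follow M\"unzner's treatment of spheres. The matrix $\tS_u$ below imitates the shape operator of a Hopf lift. The $\F_j$ are built from hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM}. We claim no novelty for the list of multiplicities in the closed case (compare \cite{Ta}), although we prove it. Background on $M$ can be found in \cite{B} and \cite{H}.

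\section{Preliminaries}

In this section we describe the focal points of a submanifold of $M$ by a symmetric matrix. The following facts are standard.

\begin{itemize}
\item[(C1)] $T_xM=\OO^2$, and each $u\ne0$ lies in exactly one {\it Cayley line} $\OO u$. The Cayley lines are $\{(a,ma):a\in\OO\}$, of slope $m\in\OO$, and $0\times\OO$. The isotropy group $Spin(9)$ permutes them transitively. For $|u|=1$ the Jacobi operator is $1$ on $V_u=\OO u\cap u^\perp$ and $\frac14$ on $(\OO u)^\perp$. The set $\exp_x(\OO u)$ is a totally geodesic $S^8$, a {\it projective line}. Each geodesic has length $2\pi$ and lies in exactly one projective line.
\item[(C2)] There are symmetric maps $P_h$ of $T_xM$, linear in $h\in\R^9$, with $P_h^2=|h|^2I$ and $\langle H(u),h\rangle=\langle P_hu,u\rangle$. The orthogonal projection onto $\OO u$ is $\frac12(I+P_{H(u)})$. Thus $S^8$ is the space of Cayley lines, and the slope is a stereographic coordinate on it.
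\item[(C3)] (Wolf \cite{Wo}) The proper complete connected totally geodesic submanifolds of dimension at least $2$ are the great spheres of projective lines, $\R P^2$, $\C P^2$ and $\HH P^2$. Each is unique up to isometry of $M$.
\item[(C4)] $M$ is the set of primitive idempotents of the exceptional Jordan algebra, and its geodesics are circles there. The eigenvalues of $\Delta$ are $j(j+11)$, and the $j$-th eigenfunctions are restrictions of polynomials of degree at most $j$. Also $M$ is simply connected, with one cell in each of the dimensions $0,8,16$.
\end{itemize}

\noindent{\bf Definition:} Let $L$ be a submanifold of codimension $c$, with tangent space $T$ and normal space $N$ at $x$. For a unit vector $u\in N$, let $S_u$ be {\it twice} the shape operator, and let $B_u:V_u\to T$ be the orthogonal projection. Put
$$\tS_u=\begin{pmatrix}S_u&B_u\\ B_u^*&0\end{pmatrix}\quad\text{on } T\oplus V_u .$$
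Let $Y$ be the Jacobi tensor along $\gamma_u(t)=\exp(tu)$ with $Y(0)=I\oplus0$ and $Y'(0)=-\frac12S_u\oplus I$ on $u^\perp=T\oplus(N\cap u^\perp)$. Put $\theta_u(t)=\det Y(t)$, in a parallel frame.

\medskip
The zeros of $\theta_u$ give the focal points of $L$, and the order of a zero is $\dim\ker Y(t)$, the multiplicity of the focal point.

\begin{theorem}
\begin{enumerate}
\item $\theta_u(t)=(2\sin\frac t2)^{c-1}\det(\cos\frac t2\,I-\sin\frac t2\,\tS_u)$. Hence the focal points in $(0,2\pi)$ occur where $\cot\frac t2$ is an eigenvalue of $\tS_u$, with the same multiplicity. There are $22$ focal points in $(0,2\pi]$, counted with multiplicity.
\item Define $\tau\in\R^9$ by $\langle\tau,h\rangle=\sum\langle P_he_i,e_i\rangle$, for an orthonormal basis $e_i$ of $T$. Then
$$\tr\tS_u^2=|S_u|^2+2|B_u|^2=|S_u|^2+\dim T+\langle\tau,H(u)\rangle .$$
\item If $\tS_u$ has $b$ positive eigenvalues, then $\dim(N\cap\OO u)\ge8-b$.
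\end{enumerate}
\end{theorem}

\pf{Proof of 1} Write $\alpha=\cos\frac t2$, $\beta=\sin\frac t2$, and let $\Pi$ be the projection of $u^\perp$ onto $V_u$. By (C1), for $\alpha\ne0$,
$$Y(t)=(I-\Pi+\alpha\Pi)\Big[\big(\alpha I-\tfrac{\beta^2}{\alpha}\Pi\big)Y(0)+2\beta Y'(0)\Big].$$
The first factor has determinant $\alpha^7$. The second is block triangular, with diagonal blocks $\alpha I-\beta S_u-\frac{\beta^2}{\alpha}B_uB_u^*$ and $2\beta I$. The first of these blocks is the Schur complement of the lower right block of $\alpha I-\beta\tS_u$. This gives the formula. The count follows because $\tS_u$ is symmetric of size $23-c$.

\pf{Proof of 2} Since $u\perp T$, the number $|B_u|^2$ is the trace on $T$ of the projection onto $\OO u$. Now use (C2).

\pf{Proof of 3} Let $r$ be the rank of $B_u$, so that $\dim(N\cap\OO u)=8-r$. On $\operatorname{im}B_u\oplus\operatorname{im}B_u^*$ the quadratic form of $\tS_u$ is non-degenerate, and it vanishes on the second summand. So it has signature $(r,r)$ there, and $r\le b$.

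\subsection{Focal points of an isoparametric hypersurface}

Let $\Sigma$ be a small piece of an isoparametric hypersurface, with unit normal $\nu$. Up to sign, $\theta_\nu'/\theta_\nu$ is the mean curvature of the parallel hypersurfaces. As $\theta_\nu$ is analytic in $t$, the function $\theta=\theta_{\nu(y)}$ does not depend on $y\in\Sigma$.

\begin{lemma}
If $t_0$ is a zero of $\theta$ of order $\mu$, then $\theta(t_0-t)=(-1)^\mu\theta(t_0+t)$.
\end{lemma}

\pf{Proof} The map $y\mapsto\exp(t_0\nu(y))$ has constant rank $15-\mu$. After shrinking $\Sigma$, it is a submersion onto a submanifold $F$ of codimension $\mu+1$. The velocities $\gamma_{\nu(y)}'(t_0)$ are normal to $F$ by the Gauss lemma. They define an immersion of $\Sigma$, since a non-zero Jacobi field cannot vanish together with its derivative. By dimension they fill an open subset of the unit normal bundle of $F$.

For $u$ in this subset, the Jacobi fields of $\Sigma$ and of $F$ are the same. Hence
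$$\theta(t_0+t)=\frac{\theta^{(\mu)}(t_0)}{\mu!}\,\theta_u(t),$$
where $\theta_u$ refers to $F$. At a fixed point of $F$, the right side is analytic in $u$ on the normal sphere $S^\mu$, which is connected. So the identity holds on all of $S^\mu$. Finally $\theta_{-u}(t)=(-1)^\mu\theta_u(-t)$. This proves the lemma.

\begin{propn}
After a translation of $t$, the function $\theta$ is a constant multiple of $\sin^{m_+}\frac{gt}2\,\cos^{m_-}\frac{gt}2$, where $g(m_++m_-)=22$ and $m_+\ge m_-$. Either $g\in\{1,2\}$ and $m_-\ge1$, or $(g,m_+,m_-)$ is $(11,1,1)$ or $(11,2,0)$.
\end{propn}

\pf{Proof} By lemma 1 the zeros of $\theta$ form an arithmetic progression, and their multiplicities alternate. Let there be $j$ distinct zeros in a period. If $j$ is even, put $g=j/2$, and let $m_+\ge m_-\ge1$ be the two multiplicities. If $j$ is odd, all multiplicities equal one number $m_+$, and we put $g=j$, $m_-=0$.

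By theorem 3(1), $g(m_++m_-)=22$. The two functions in the statement are then forms of degree $22$ in $(\cos\frac t2,\sin\frac t2)$ with the same $22$ zeros, so they are proportional. Multiplicities are at most $15$, so $j\ne1$. The remaining possibilities are those listed.

\section{Proof of theorem 2}

Let $t$ be the signed distance from $\Sigma$, translated as in proposition 1, and put $f=\cos gt$ near $\Sigma$. We have $\Delta f=-f''-(\theta'/\theta)f'$, and this gives (\ref{CM}). So, for a suitable constant, $\varphi=f+\text{const}$ satisfies $\Delta\varphi=\lambda\varphi$ with $\lambda=g(g+11)$. In particular $f$ is analytic.

\begin{lemma}
Every local solution $f$ of {\rm(\ref{CM})} on a connected open set extends to $M$.
\end{lemma}

\pf{Proof} The metric comes from an invariant inner product on the Lie algebra of $F_4$. Let $X_a$ be the Killing fields of an orthonormal basis. They commute with $\Delta$, and $|\nabla\psi|^2=\sum(X_a\psi)^2$ for every function $\psi$. Put
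$$Q_j=\sum_{a_1,\dots,a_j}(X_{a_1}\cdots X_{a_j}\varphi)^2 .$$
Each $X_{a_1}\cdots X_{a_j}\varphi$ is a local eigenfunction with eigenvalue $\lambda$. Therefore $Q_{j+1}=(\lambda-\frac12\Delta)Q_j$.

By (\ref{CM}), the span of $1,f,f^2$ is invariant under $\Delta$, and $|f|\le1$. This span contains $Q_0=\varphi^2$. Hence $Q_j\le C^{2j+2}$ for all $j$, with $C$ depending only on $g$ and $m_\pm$.

A unit speed geodesic is an integral curve of a field $\sum y_aX_a$ with $\sum y_a^2=1$. By the Cauchy--Schwarz inequality, the $j$-th derivative of $\varphi$ along it is at most $C^{j+1}$ in absolute value. So the Taylor series of $\varphi\circ\exp_x$ defines an analytic function on all of $T_xM$.

Thus every germ of a solution at a point $x$ extends to the open ball of radius $\pi$ about $x$, where it still solves (\ref{CM}). It can therefore be continued along every path. Since $M$ is simply connected, the lemma follows.

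\medskip
Now $\varphi$ is a global eigenfunction. By (C4), $f$ is a trigonometric polynomial of degree at most $g$ on every geodesic.

The only critical values of $f$ are $\pm1$. Wang \cite{Wa} proved that if $|\nabla f|^2$ is a smooth function of $f$ on a complete connected manifold, then the maximum and minimum sets of $f$ are smooth submanifolds, and the regular level sets are tubes around each of them. So $M$ is the union of disc bundles over $F_+$ and $F_-$ with common boundary $\Sigma_0=f^{-1}(0)$.

On $F_\pm$ the Hessian of $f$ is $\mp g^2$ times the projection onto the normal space. Taking its trace and using (\ref{CM}), we find that every component of $F_\pm$ has codimension $m_\pm+1$. If $m_-\ge1$, then $F_\pm$ is connected, being a deformation retract of $M\setminus F_\mp$. Since $\Sigma_0$ has odd dimension,
\begin{equation}\label{chi}
\chi(F_+)+\chi(F_-)=\chi(M)=3 .
\end{equation}

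\begin{lemma}
$g\ne11$.
\end{lemma}

\pf{Proof} If $(m_+,m_-)=(2,0)$, both $F_\pm$ have odd dimension, contradicting (\ref{chi}).

Let $m_\pm=1$, and use cohomology mod $2$. By the Mayer--Vietoris sequence,
$$H^i(\Sigma_0)=H^i(F_+)\oplus H^i(F_-)\qquad(1\le i\le6).$$
In particular the normal bundles $\nu_\pm$ of $F_\pm$ have $w_2=0$. The Gysin map $\delta_\pm:H^i(\Sigma_0)\to H^{i-1}(F_\pm)$ is then onto, with kernel $H^i(F_\pm)$. For $1\le i\le6$ it restricts to an isomorphism $H^i(F_\mp)\to H^{i-1}(F_\pm)$.

So $H^1(F_+)=\{0,a\}$ and $H^1(F_-)=\{0,b\}$, with $\delta_+b=1$ and $\delta_-a=1$. Since $Sq^1$ multiplies the Thom class by $w_1$, we have $\delta_+(b^2)=w_1(\nu_+)$ and $\delta_-(a^2)=w_1(\nu_-)$.

If $w_1(\nu_-)=0$, then $a^2=0$. If $w_1(\nu_+)=0$, then $b^2=0$. If neither vanishes, then $a^2+ab+b^2$ is killed by both $\delta_\pm$, so it is zero. Multiplying by $a+b$ gives $a^3=b^3$, and both sides vanish because they lie in different summands. In all cases $w_1(\nu_\pm)^3=0$. Hence
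$$w(F_\pm)=w(M)|_{F_\pm}\,\big(1+w_1(\nu_\pm)+w_1(\nu_\pm)^2\big).$$
The class $w(M)$ lives in degrees $0,8,16$, so $w_{14}(F_\pm)=0$. Both Euler characteristics are therefore even, contradicting (\ref{chi}).

\medskip
Suppose $g=1$. By (C4), $f(X)=\langle A,X\rangle$ for an element $A$ of the Jordan algebra. After an isometry, $A$ is diagonal \cite{H}. The three diagonal idempotents are critical points of $f$, so the entries of $A$ are $\pm1$, and they are not all equal. Therefore $f=\pm\cos d(x,\cdot)$ for some point $x$, and $(m_+,m_-)=(15,7)$.

Suppose $g=2$, so that $m_++m_-=11$ and $m_+\ge6$. For any unit normal $u$ of $F_+$, (\ref{CM}) gives $\theta_u=\sin^{m_+}t\,\cos^{m_-}t$. By theorem 3,
\begin{equation}\label{spec}
\tS_u\text{ has eigenvalues }1,\,-1,\,0\text{ with multiplicities }m_-,\,m_-,\,m_+ ,
\end{equation}
\begin{equation}\label{fib}
\dim(N\cap\OO u)\ge m_+-3 .
\end{equation}
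If $m_+\ge8$, then $\dim N\ge9$, so $N$ meets two different Cayley lines. Then (\ref{fib}) gives $2(m_+-3)\le m_++1$, which is false.

If $m_+=6$, then $\dim F_+=9$, so $\chi(F_-)=3$. But $F_-$ is a closed $10$-manifold, and it is simply connected because it is a deformation retract of $M\setminus F_+$. So its Euler characteristic is even. Hence $(m_+,m_-)=(7,4)$.

In both cases $\Sigma$ lies in a regular level set of $f$. So the given connected hypersurface is analytic, and all of it lies in that level set. This proves theorem 2.

\section{Proof of theorem 1}

\noindent{\bf Proof of 1:} For $g=1$ we have seen that the level sets of $f$ are geodesic spheres. Let $g=2$, and let $T$ and $N$ be the tangent and normal spaces of $F_+$ at a point. Both have dimension $8$. By (\ref{fib}), a Cayley line meets $N$ either trivially or in dimension at least $4$.

\begin{lemma}
There is $s\in[0,1]$ such that, for every unit $u\in N$, the eigenvalues of $B_u^*B_u$ are $1-s^2$ (four times) and $0$ (three times).
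\end{lemma}

\pf{Proof} If $N$ is a Cayley line, take $s=1$. Otherwise every non-trivial intersection of $N$ with a Cayley line has dimension exactly $4$, and any two of them span $N$. Using $Spin(9)$, we may write
$$N=\{(a,m_0a+d):a\in D_1,\ d\in D_2\},$$
where $D_1,D_2\subset\OO$ are $4$-dimensional.

The line of slope $m_0+e$ meets $N$ in a copy of $\{a\in D_1:ea\in D_2\}$. So it meets $N$ non-trivially exactly when $eD_1\subset D_2$. These $e$ form a linear space. For a fixed non-zero $a\in D_1$, the map $e\mapsto ea$ is an isomorphism of this space onto $D_2$. Hence, by (C2), the lines meeting $N$ form a round $4$-sphere in $S^8$. Let $h_0\in\R^9$ be its centre and put $s=|h_0|<1$.

Let $\Gamma_h$ be the compression of $P_h$ to $N$. All unit $u\in N$ satisfy $\langle H(u),h_0\rangle=s^2$, so $\Gamma_{h_0}=s^2I$. Let $h=H(u)$, and let $h'=2h_0-h$ be the opposite point of the $4$-sphere. Then $\Gamma_h+\Gamma_{h'}=2s^2I$. Each of $\Gamma_h,\Gamma_{h'}$ is the identity on the intersection of $N$ with the corresponding line. So $\Gamma_h$ has eigenvalues $1$ and $2s^2-1$, four times each.

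By (C2), the squared cosines of the principal angles between $N$ and $\OO u$ are therefore $1$ and $s^2$, four times each. Since $T=N^\perp$, the lemma follows.

\medskip
By (\ref{spec}), $\tS_u^3=\tS_u$. The right-hand blocks of this equation read
$$B_u^*S_uB_u=0,\qquad S_u^2B_u=B_u(I-B_u^*B_u)=s^2B_u .$$
If $0<s<1$, these give $T=\operatorname{im}B_u\oplus S_u(\operatorname{im}B_u)$ and $S_u^2=s^2I$. If $s=1$, then $B_u=0$, and (\ref{spec}) again gives $S_u^2=s^2I$.

But $S_u$ is linear in $u\in N$. So for $s>0$ the $8$-dimensional space $T$ would be a module over the Clifford algebra with eight generators. That algebra is the algebra of real $16\times16$ matrices, so this is impossible.

Hence $s=0$, and theorem 3(2) gives $|S_u|^2=8-2|B_u|^2=0$. Thus $F_+$ is totally geodesic of dimension $8$. It is not a projective line, since $N$ is not a Cayley line. By (C3) it is an $\HH P^2$, and the level sets of $f$ are the tubes around it.

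\medskip\noindent{\bf Remark:} The hypersurfaces in part 1 are the principal orbits of $Spin(9)$ and $Sp(3)\cdot Sp(1)$ \cite{I}. So they are isoparametric, and every isoparametric hypersurface of $M$ has constant principal curvatures.

\subsection{Proof of 2}

Let $\F$ be a non-trivial polar foliation of codimension $k$. We use the following known facts. The first three are from \cite{A,AT}.

\begin{itemize}
\item[(P1)] Every vector normal to a leaf is tangent to a section. On the normal space $N_x$ of the leaf through $x$, $\F$ induces a polar foliation $\F_x$, which restricts to the unit sphere. Its sections are the tangent spaces of the sections through $x$. If $\{x\}$ is a leaf, then $\exp_x$ maps the leaves of $\F_x$ onto those of $\F$.
\item[(P2)] Let $Z,Z'$ be sections, and let $x\in Z$ and $x'\in Z'$ lie on the same leaf. Then there is an isometry between their universal covers which takes $x$ to $x'$ and takes every point to a point on the same leaf.
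\item[(P3)] The singular points of a section form a locally finite union of totally geodesic hypersurfaces, the {\it mirrors}. The reflection in a mirror keeps every point on its leaf. Each mirror has a positive multiplicity. The leaf through $x$ has dimension $16-k$ minus the sum of the multiplicities of the mirrors through $x$.
\item[(P4)] Let $\gamma$ be a geodesic of a section, not contained in a mirror. The leaf through $\gamma(0)$ has a $(16-k)$-dimensional space of Jacobi fields along $\gamma$ whose values span the tangent spaces of the leaves \cite{LT}. Its other Jacobi fields are supplied by those of the section that vanish at $\gamma(0)$. So the focal multiplicity of $\gamma(t)$ is its conjugate multiplicity in the section plus the multiplicities of the mirrors through it.
\item[(P5)] (Wilking \cite{Wi}) For a singular Riemannian foliation with more than one leaf on a complete manifold of positive curvature, any two points are joined by a broken geodesic perpendicular to the leaves.
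\end{itemize}

Let $k=1$. By (P2), (P4) and theorem 3(1), $\theta_\nu$ is locally constant along a regular leaf. So this leaf is isoparametric. The other leaves are its parallel and focal manifolds, and part 1 gives 2(a). From now on $k\ge2$.

\begin{lemma}
The sections are totally geodesic copies of $\R P^2$.
\end{lemma}

\pf{Proof} In each submanifold listed in (C3), a geodesic has fewer than $22$ conjugate points in $(0,2\pi]$. By (P4) and theorem 3(1), there are mirrors. This excludes $\C P^2$ and $\HH P^2$, which have no totally geodesic hypersurfaces. By (P2), all sections have the same type.

Suppose that they are spheres, so that each section of $\F_x$ lies in a Cayley line. We claim that $N_x$ lies in one Cayley line. This is clear if $\dim N_x=2$. Otherwise apply (P5) to the unit sphere of $N_x$. A great circle perpendicular to the leaves lies in a section, so $H$ is constant on it. Hence $H$ is constant on this sphere, as claimed.

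Let $\ell(x)$ be the projective line through $x$ tangent to $N_x$. A geodesic perpendicular to the leaves lies in $\ell(x)$ for each of its points $x$. By (C1), $\ell$ is constant along it. By (P5), $\ell$ is constant on $M$. This is absurd, since $x\in\ell(x)$.

\medskip
Fix a section $Z=\R P^2$. Its mirrors come from the reflecting planes of a finite reflection group $W\subset O(3)$, and the multiplicities are $W$-invariant.Take $x\in Z$ and a unit vector $u\in T_xZ$ not tangent to a mirror. The geodesic $\gamma_u$ meets each mirror not containing $x$ at exactly one time $t_i\in(0,2\pi)$. By (P4) and theorem 3(1),
\begin{equation}\label{mir}
\text{the eigenvalues of }\tS_u\text{ are the }\cot(t_i/2),\text{ with the multiplicities of the mirrors.}
\end{equation}
By continuity, the resulting formulas hold for all unit $u\in T_xZ$. Taking $x$ regular, we see that the multiplicities of all the mirrors add up to $22-1=21$.

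\pf{The reducible case} Suppose that $W$ preserves a line of $\R^3$, and let $x\in Z$ be the corresponding point. Every mirror passes through $x$ or lies at distance $\pi$ from $x$. By (\ref{mir}), $\tS_u=0$, and hence $\OO u\subset N_x$, for all unit $u\in T_xZ$. An orthonormal basis of $T_xZ$ gives two orthogonal Cayley lines. So $N_x=T_xM$, and $\{x\}$ is a leaf.

Now $\F_x$ restricts to an isoparametric family of hypersurfaces in $S^{15}$. The normal to a regular leaf at $u$ spans, together with $u$, a plane of curvature $\frac14$. So it is perpendicular to $\OO u$, and the leaves are unions of Hopf fibres. Since $H$ is a Riemannian submersion up to scale, with totally geodesic fibres, the family descends to an isoparametric family in $S^8$.

By \cite{Mun}, its number of principal curvatures belongs to $\{1,2,3,4,6\}$ and divides $14$. So this number is $1$ or $2$, and the family consists of the orbits of some $SO(j)\times SO(9-j)$. By (P1), $\F=\F_j$.

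Conversely, each $\F_j$ is a polar foliation. Let $K_j\subset Spin(9)$ be the connected subgroup covering $SO(j)\times SO(9-j)$. The tangent spaces of the leaves are spanned by the Killing fields of $K_j$ and by smooth fields tangent to the spheres $\exp_x(tH^{-1}(h))$, $0<t<\pi$. The totally geodesic planes $\R P^2$ through $x$ are everywhere perpendicular to these spheres. Every vector normal to a leaf is tangent to such a plane. So a geodesic perpendicular to one leaf stays perpendicular to the spheres and to the Killing fields, hence to all leaves it meets. The sections are the planes whose directions at $x$ are mapped by $H$ to a great circle perpendicular to the orbits.

The four foliations differ in the dimensions of their singular leaves. The groups $K_1,K_2,K_3$ act with cohomogeneity two \cite{PT}, so $\F_1,\F_2,\F_3$ are homogeneous.

A connected group whose orbits are the leaves of $\F_4$ would lie in $K_4$. Now $K_4$ commutes with the symmetric involution $\sigma=P_{e_1}P_{e_2}P_{e_3}P_{e_4}$, where $e_i$ is the standard basis of $\R^9$. This involution anticommutes with $P_{e_1},\dots,P_{e_4}$. So the unit spheres of both its eigenspaces lie over the single orbit $S^8\cap(0\times\R^5)$. The corresponding leaves are therefore not orbits, and $\F_4$ is inhomogeneous.

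\pf{The irreducible case} Here $W$ is of type $A_3$, $H_3$ or $B_3$. The first two have $6$ and $15$ mirrors, all conjugate, and neither number divides $21$. So $W=B_3$. Let the three mirrors $x_i=0$ have multiplicity $m_1$, and let the six mirrors $x_i=\pm x_j$ have multiplicity $m_2$. Then $m_1+2m_2=7$.

Let $L$ be the leaf through $[0:0:1]$. By (P3),
$$\dim L=14-2m_1-2m_2=2m_2\le6 .$$
By (\ref{mir}), for $u=(u_1,u_2)$ tangent to $Z$ at this point, $\tS_u$ has eigenvalues $\pm u_1,\pm u_2$, each $m_2$ times, and $0$. By (P1) and (P2), every unit normal vector of $L$ corresponds to such a $u$. Hence $\tr\tS_u^2=\dim L$, and theorem 3(2) becomes
$$|S_u|^2=-\langle\tau,H(u)\rangle .$$
The normal space of $L$ has dimension at least $10$, so it meets every Cayley line. Thus $\langle\tau,h\rangle\le0$ for all $h\in S^8$. This forces $\tau=0$ and $S_u=0$. So $L$ is totally geodesic. A sphere in a projective line has $\tau\ne0$. By (C3), $L$ is $\R P^2$ if $m_2=1$ and $\C P^2$ if $m_2=2$, and $m_2=3$ does not occur.

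Next we show that $L$ determines $\F$. The function
$$q(u)=\tr(B_u^*B_u)^2=\tfrac12\tr\tS_u^4=m_2(u_1^4+u_2^4)$$
on the unit normal bundle of $L$ depends only on $L$. On the unit circle, $u_1^4+u_2^4$ separates the orbits of the stabiliser of $[0:0:1]$ in $W$. By (P2) and (P3), the leaves of $\F$ are therefore exactly the sets $\{\exp(tu):q(u)=c\}$, for fixed $t$ and $c$. So there is at most one foliation for $\R P^2$ and at most one for $\C P^2$.

Both exist. The groups $SO(3)\times G_2$ and $SU(3)\cdot SU(3)$ act polarly with cohomogeneity two and without fixed points, and they have an orbit $\R P^2$ and $\C P^2$ respectively \cite{GK,PT}. Having no fixed point, they belong to the irreducible case. There, by (P3), every leaf other than $L$ has dimension at least $8$, so these orbits are the leaves $L$. This gives 2(c) and completes the proof of theorem 1.

\begin{thebibliography}{99}
\bibitem{A} M. M. Alexandrino, Singular Riemannian foliations with sections, Illinois J. Math. 48 (2004).
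\bibitem{AT} M. M. Alexandrino and D. T\"oben, Singular Riemannian foliations on simply connected spaces, Differential Geom. Appl. 24 (2006).
\bibitem{B} A. L. Besse, {\it Manifolds all of whose geodesics are closed}, Springer, 1978.
\bibitem{Ch} Q.-S. Chi, Isoparametric hypersurfaces with four principal curvatures, IV, J. Differential Geom. 115 (2020).
\bibitem{D} M. Dom\'{\i}nguez-V\'azquez, Isoparametric foliations on complex projective spaces, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{DG} M. Dom\'{\i}nguez-V\'azquez and C. Gorodski, Polar foliations on quaternionic projective spaces, Tohoku Math. J. 70 (2018).
\bibitem{FKM} D. Ferus, H. Karcher and H. F. M\"unzner, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, Math. Z. 177 (1981).
\bibitem{GK} C. Gorodski and A. Kollross, Some remarks on polar actions, Ann. Global Anal. Geom. 49 (2016).
\bibitem{H} F. R. Harvey, {\it Spinors and calibrations}, Academic Press, 1990.
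\bibitem{I} K. Iwata, Compact transformation groups on rational cohomology Cayley projective planes, Tohoku Math. J. 33 (1981).
\bibitem{LT} A. Lytchak and G. Thorbergsson, Curvature explosion in quotients and applications, J. Differential Geom. 85 (2010).
\bibitem{Mun} H. F. M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren, I and II, Math. Ann. 251 (1980) and 256 (1981).
\bibitem{Mur} T. Murphy, Curvature-adapted submanifolds of symmetric spaces, Indiana Univ. Math. J. 61 (2012).
\bibitem{PT} F. Podest\`a and G. Thorbergsson, Polar actions on rank-one symmetric spaces, J. Differential Geom. 53 (1999).
\bibitem{RS} A. Ranjan and G. Santhanam, The first eigenvalue of $P$-manifolds, arXiv preprint, November 1995.
\bibitem{Ta} Z. Tang, Multiplicities of equifocal hypersurfaces in symmetric spaces, Asian J. Math. 2 (1998).
\bibitem{Th} G. Thorbergsson, Isoparametric foliations and their buildings, Ann. of Math. 133 (1991).
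\bibitem{Wa} Q.-M. Wang, Isoparametric functions on Riemannian manifolds, I, Math. Ann. 277 (1987).
\bibitem{Wi} B. Wilking, A duality theorem for Riemannian foliations in nonnegative sectional curvature, Geom. Funct. Anal. 17 (2007).
\bibitem{Wo} J. A. Wolf, Elliptic spaces in Grassmann manifolds, Illinois J. Math. 7 (1963).
\end{thebibliography}
\end{document}
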